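# Compact exact G₂-manifolds and their symmetries

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fowdar proved that an exact G₂-structure on a closed 7-manifold has no infinitesimal symmetry, and noted that it is not known whether such a structure exists. We construct the first examples and prove a sharp form of his theorem. The automorphism groups of closed exact G₂-manifolds are exactly the finite groups. On any covering space, every non-zero infinitesimal symmetry grows exponentially, and such symmetries do occur.

## 1. Introduction

A G₂-structure on a 7-manifold is a smooth 3-form φ that is linearly equivalent at each point to

$$\varphi_0=dx_{123}+dx_1\wedge(dx_{45}+dx_{67})+dx_2\wedge(dx_{46}-dx_{57})-dx_3\wedge(dx_{47}+dx_{56}).$$

Such forms are called *definite*. Definiteness is an open condition. A definite form determines a metric and an orientation by

$$\iota_Y\varphi\wedge\iota_Y\varphi\wedge\varphi=6|Y|^2\,\mathrm{vol}.\tag{1}$$

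The structure is *exact* if φ is exact. Every Laplacian soliton on a closed manifold that is not torsion-free is exact [LW, Fo]. Closed manifolds are assumed connected throughout.

### Previous results

Our starting point is the following result [Fo, Theorem 4.15 and Corollary 4.14].

**Theorem (Fowdar).** *An exact G₂-structure on a closed manifold admits no non-zero vector field with $\mathcal L_Y\varphi=0$, and no non-zero closed 2-form of pure type $\Lambda^2_7$ or $\Lambda^2_{14}$. In particular this holds for compact Laplacian solitons that are not torsion-free.*

Related restrictions on symmetry are due to Podestà–Raffero [PR], Haskins–Nordström [HN] and Kennon [K2].

Fowdar points out that it is an important open problem whether any closed manifold admits an exact G₂-structure. Exact structures exist on some unimodular Lie groups [FFR], but the known results in the compact case are negative. Fino, Martín-Merchán and Raffero [FMR] proved that no compact quotient of a Lie group has an invariant exact G₂-structure. Kennon [K1] excluded extremally Ricci-pinched structures. To my knowledge no compact example was known.

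### New results

Let $G=PSL(2,\mathbb R)$. Closed hyperbolic 3-manifolds that fibre over the circle exist by Thurston's hyperbolisation theorem.

**Theorem A.** *There exist closed 7-manifolds with exact G₂-structures.*

*More precisely, let B be any closed oriented hyperbolic 3-manifold that fibres over the circle. There are a smooth 4-manifold X homeomorphic to a circle bundle over B, a principal G-bundle P → X, and a G-invariant 2-form on P whose differential φ is definite. Hence φ descends to an exact G₂-structure on the closed manifold M = P/Λ, for every cocompact lattice Λ ⊂ G.*

If ζ is any closed 3-form on M, then ζ + Kφ is definite for large K. So *every* class in $H^3(M;\mathbb R)$ contains closed G₂-structures, and these have arbitrarily large volume.

**Theorem B (sharp form of Fowdar's theorem).**

1. *Let (M,φ) be a closed exact G₂-manifold and $\hat M$ any connected covering space. Let $B_r$ be the ball of radius r about a fixed point of $\hat M$. Every non-zero vector field Y on $\hat M$ with $\mathcal L_Y\varphi=0$ satisfies*
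$$\limsup_{r\to\infty}\frac1r\log\sup_{B_r}|Y|>0.$$
*Every non-zero closed 2-form ω of pure type on $\hat M$ satisfies*
$$\liminf_{r\to\infty}\frac1r\log\int_{B_r}|\omega|^2>0.$$
2. *Exponential growth is the exact threshold for symmetries. There are closed exact G₂-manifolds with a covering on which G acts freely by automorphisms, and the generating vector fields grow at most exponentially.*
3. *A group is the full automorphism group of a closed exact G₂-manifold if and only if it is finite.*

Fowdar's theorem is the case $\hat M=M$ of part 1. Our examples are aspherical. We do not decide whether compact expanding solitons exist, or whether $S^7$ has a closed G₂-structure, a problem recorded as open in [FF].

### Method and credit

Section 2 builds an exact G₂-structure from a volume-preserving Anosov flow on a 4-manifold whose flux 3-form is exact. Such a flow has no global cross-section, so Verjovsky's conjecture would have ruled it out. Fenley, Mann and Potrie [FMP] recently disproved that conjecture.

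In Section 3 we use their topological flow. We also use their idea, which they attribute to Tholozan, of pulling back the area measure by a Cannon–Thurston map. The additional steps are to find an invariant volume with exact flux, and to smooth the flow while keeping the flux exact (Section 4). Asaoka [A] constructs invariant volumes for transitive codimension-one Anosov flows up to orbit equivalence, but we need to control the flux class. We therefore give a direct construction from the Cannon–Thurston theorem.

## 2. From flows to exact G₂-structures

Let R be a nowhere-zero vector field on a closed 4-manifold X. Its flow acts on the normal bundle $N=TX/\mathbb RR$, so $\mathcal L_Rq$ is defined for any quadratic form q on N.

**Definition.** A *Lyapunov triple* (R,ν,q) on X consists of the following smooth objects:

- a nowhere-zero vector field R;
- a nowhere-zero **exact** 3-form ν with $\iota_R\nu=0$;
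- a time-orientable metric q of signature (2,1) on N such that $\mathcal L_Rq$ is positive definite.

The form q is a Lyapunov form in the sense of Lewowicz [L]. It is the only expression of hyperbolicity that we use.

**Proposition 1.** *If X has a Lyapunov triple, then there are a principal G-bundle π: P → X and a G-invariant 2-form on P with definite differential.*

The following lemma and the rescaling in the proof are familiar from coassociative fibrations [D]. For homogeneous closed G₂-structures on non-solvable groups, see [FR].

**Lemma 2.** *Let $(\mathbb R^7)^*=\langle w^1,w^2,w^3\rangle\oplus U$. Let $\omega_1,\omega_2,\omega_3\in\Lambda^2U$ be such that the matrix $(\omega_j\wedge\omega_k)$ is definite. Then*
$$\sum_j w^j\wedge\omega_j+f\,w^{123}$$
*is definite for all non-zero f of one sign, and for no f of the opposite sign.*

*Proof.* Make a linear change of the $w^j$ and the dual change of the $\omega_j$ so that $\omega_j\wedge\omega_k=2\delta_{jk}\mathrm{vol}_U$. The $\omega_j$ are then an orthogonal basis of the self-dual forms of a metric on U. After possibly changing the signs of all $w^j$ and $\omega_j$, they are the three 2-forms appearing in $\varphi_0$, in a suitable basis of U. These changes multiply f by a fixed non-zero constant.

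Scaling the $w^j$ by $a>0$ and the basis of U by $a^{-1/2}$ reduces us to $f=\pm1$. For $f=1$ we have $\varphi_0$. For $f=-1$ the left side of (1) has opposite signs for $Y=\partial_1$ and $Y=\partial_4$, so the form is not definite. ∎

*Proof of Proposition 1.* The Killing form ⟨ , ⟩ of $\mathfrak g=\mathfrak{sl}(2,\mathbb R)$ has signature (2,1), and the adjoint action identifies G with $SO_0(\mathfrak g)$. Fix a basis $b_1,b_2,b_3$ with $\langle b_1,[b_2,b_3]\rangle=1$.

The bundle N is oriented by ν. Choose time orientations of N and $\mathfrak g$. Let P be the bundle of isometries $u:\mathfrak g\to(N_x,q)$ that preserve orientation and time orientation. This is a connected principal G-bundle.

Let $w=\sum w^ib_i$ be the tautological form, $w_u(Y)=u^{-1}(\pi_*Y\bmod R)$. Let $\sigma=\sum\sigma^ib_i$ be any connection form. Let α be the pullback of a 1-form on X taking the value 1 on R. Then $(\alpha,w^i,\sigma^i)$ is a coframe on P. Both w and σ are Ad-equivariant, so
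$$\beta=-\langle w\wedge\sigma\rangle$$
is G-invariant.

The forms
$$T=dw+[\sigma\wedge w],\qquad \Omega=d\sigma+\tfrac12[\sigma\wedge\sigma]$$
are horizontal. Their components are therefore combinations of the $\alpha\wedge w^j$ and the $w^j\wedge w^k$. Define functions $S_{ij}$ by
$$\langle b_i,T\rangle=\sum_jS_{ij}\,\alpha\wedge w^j+(\text{terms in }w^j\wedge w^k).$$

The horizontal lift $\tilde R$ of R is annihilated by w and σ, so $\mathcal L_{\tilde R}w=\iota_{\tilde R}T$. Since $\pi^*q=\langle w,w\rangle$, we obtain
$$\pi^*(\mathcal L_Rq)=2\sum_{i,j} S_{ij}\,w^iw^j.$$
Thus $S+S^{\mathsf T}$ is positive definite.

Invariance of the Killing form gives
$$\langle[\sigma\wedge w]\wedge\sigma\rangle=\langle w\wedge[\sigma\wedge\sigma]\rangle=2(w^1\wedge\sigma^{23}+w^2\wedge\sigma^{31}+w^3\wedge\sigma^{12}).$$
Hence
$$d\beta=-\langle T\wedge\sigma\rangle+\tfrac12\langle w\wedge[\sigma\wedge\sigma]\rangle+\langle w\wedge\Omega\rangle=\sum_jw^j\wedge\omega_j+\varrho.\tag{2}$$
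Here every term of ϱ contains at least two factors $w^i$, and
$$\omega_j=\sum_iS_{ij}\,\alpha\wedge\sigma^i+\sigma^k\wedge\sigma^l,\qquad (j,k,l)\text{ cyclic}.$$
These forms satisfy
$$\omega_j\wedge\omega_k=(S_{jk}+S_{kj})\,\alpha\wedge\sigma^{123},$$
so Lemma 2 applies at every point.

We have $\pi^*\nu=f\,w^{123}$ with f nowhere zero. At each point exactly one of the two forms $\sum w^j\wedge\omega_j\pm\pi^*\nu$ is definite. The sign is constant, because definiteness is open and P is connected. Replacing ν by −ν if necessary, and keeping P fixed, we may assume the sign is +.

Write $\nu=d\zeta$ and set
$$\varphi=d(\beta+\varepsilon^{-2}\pi^*\zeta).\tag{3}$$
Let $A_\varepsilon$ be the automorphism of $\Lambda^*T^*P$ that multiplies each $w^j$ by ε and fixes α and the $\sigma^i$. By (2),
$$\varepsilon^{-1}A_\varepsilon\varphi=\sum_j w^j\wedge\omega_j+\pi^*\nu+O(\varepsilon)$$
uniformly on compact sets. So for small ε > 0 the form φ is definite on a compact set that meets every fibre. By G-invariance it is definite on all of P. ∎

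## 3. A C¹ flow with exact flux

Let $B=\Gamma\backslash\mathbb H^3$ be as in Theorem A, with connected fibre Σ. Conjugation on the normal subgroup $\pi_1\Sigma$ gives an orientation-preserving action of Γ on $S^1=\partial\pi_1\Sigma$. Its restriction to $\pi_1\Sigma$ is the Fuchsian boundary action, so every orbit is dense. We use the ball model of $\mathbb H^3$, with boundary $S^2$.

**Theorem (Cannon–Thurston [CT]).** *There is a continuous Γ-equivariant surjection $c:S^1\to S^2$ whose fibres are finite and have uniformly bounded cardinality.*

For the bound on the fibres, see also the introduction of [KL], or [FMP, §1].

Write dA for the area form of $S^2$, and $|\gamma'(\eta)|$ for the conformal factor of γ ∈ Γ at $\eta\in S^2$. Recall that
$$|\gamma\xi-\gamma\eta|^2=|\gamma'(\xi)|\,|\gamma'(\eta)|\,|\xi-\eta|^2.\tag{4}$$

**Lemma 3** (compare [FMP]). *The circle has a coordinate $s\in\mathbb R/\ell\mathbb Z$ in which each γ ∈ Γ acts as a C¹ diffeomorphism with*
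$$\gamma^*ds=|\gamma'(c(s))|^2\,ds.$$
*Moreover, the measure $c_*(ds)$ is a constant multiple of dA.*

*Proof.* For a Borel set $E\subset S^1$, put
$$m(E)=\int_{S^2}\#\big(E\cap c^{-1}(\eta)\big)\,dA(\eta).$$
If E is a half-open arc, the integrand is the pointwise limit of $\sum_j1_{c(E_j)}$ over finer and finer partitions of E into half-open arcs. It is therefore measurable. Dynkin's lemma extends measurability to all Borel sets.

So m is a finite non-zero measure without atoms. Equivariance of c and a change of variables give
$$m(\gamma E)=\int_E|\gamma'(c(s))|^2\,dm(s).\tag{5}$$
The support of m is closed and Γ-invariant, so it is all of $S^1$. Arc length with respect to m is therefore a coordinate s. The integrand in (5) is continuous and positive, which proves the first claim.

The density of $c_*m$ is the bounded Γ-invariant function $\#c^{-1}(\eta)$. Its harmonic extension to $\mathbb H^3$ descends to the closed manifold B, so it is constant. Hence the density is constant almost everywhere. ∎

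We use Hopf coordinates (ξ,η,t) on $T^1\mathbb H^3$. For a unit vector based at x, the points ξ ≠ η are the backward and forward endpoints of its geodesic, and
$$t=\log\frac{1-|x|^2}{|x-\eta|^2}.$$
The geodesic flow $g_\tau$ is translation in t. The Liouville measure is a constant multiple of $|\xi-\eta|^{-4}dA(\xi)\,dA(\eta)\,dt$. An element γ sends t to $t-\log|\gamma'(\eta)|$.

Define
$$\hat X=\{(s,\eta,t)\in S^1\times S^2\times\mathbb R:\ c(s)\ne\eta\},$$
with the action
$$\gamma(s,\eta,t)=(\gamma s,\ \gamma\eta,\ t-\log|\gamma'(\eta)|).$$
The set $\hat X$ is open in $S^1\times S^2\times\mathbb R$, and the action is C¹ by Lemma 3. The map
$$v:\hat X\to T^1\mathbb H^3,\qquad v(s,\eta,t)=(c(s),\eta,t),$$
is continuous and equivariant.

A unit vector is determined by its base point and its backward endpoint. So sending (s,η,t) to the pair consisting of the base point of v(s,η,t) and s is an equivariant homeomorphism $\hat X\to\mathbb H^3\times S^1$. The action on $\hat X$ is therefore free, properly discontinuous and cocompact. Thus
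$$X=\Gamma\backslash\hat X$$
is a closed C¹ manifold, and it is an oriented topological circle bundle $p:X\to B$.

Translation in t descends to a C¹ flow $\phi_\tau$ on X, with continuous generator $R=\partial_t$. The induced map $v:X\to T^1B$ satisfies $v\circ\phi_\tau=g_\tau\circ v$.

By (4) and Lemma 3, the following continuous tensors are Γ-invariant:
$$h=e^{2t}g_{S^2},\qquad \theta=\frac{e^{-2t}\,ds}{|c(s)-\eta|^{4}},\qquad \mu=\frac{dt\wedge ds\wedge dA(\eta)}{|c(s)-\eta|^{4}}.$$
So they descend to X. The volume form μ is invariant under the flow. The tensors h and θ are defined on $N=TX/\mathbb RR$. There h is positive semidefinite of rank two, $h+\theta^2$ is positive definite, and
$$\phi_\tau^*h=e^{2\tau}h,\qquad \phi_\tau^*\theta=e^{-2\tau}\theta.\tag{6}$$

The next lemma says that Schwartzman's asymptotic cycle [S] of μ vanishes.

**Lemma 4.** *For every C¹ map $f:X\to\mathbb R/\mathbb Z$, we have $\int_Xdf(R)\,\mu=0$.*

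*Proof.* The restriction of the bundle X → B to Σ is the circle bundle of the Fuchsian boundary action. This is $T^1\Sigma$, whose Euler number is non-zero. So the Euler class of X → B has infinite order. By the Gysin sequence, $p^*:H^1(B;\mathbb Z)\to H^1(X;\mathbb Z)$ is onto. Hence
$$f=f_0\circ p+k\pmod{\mathbb Z}$$
for some smooth $f_0:B\to\mathbb R/\mathbb Z$ and some continuous $k:X\to\mathbb R$.

Lifting this identity to ℝ along an orbit segment gives
$$\int_0^1df(R)(\phi_\tau z)\,d\tau=\int_0^1df_0\big(v(\phi_\tau z)\big)\,d\tau+k(\phi_1z)-k(z).$$
Integrate over z with respect to the invariant measure μ. We get
$$\int_Xdf(R)\,\mu=\int_{T^1B}df_0(y)\,d(v_*\mu)(y).$$
By the last assertion of Lemma 3, $v_*\mu$ is a constant multiple of the Liouville measure. That measure is invariant under $y\mapsto-y$, while the integrand is odd. So the integral is zero. ∎

## 4. Smoothing, and the proof of Theorem A

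Let $\chi_\delta\ge0$ be a standard mollifier on $\mathbb R^n$, supported in the ball of radius δ.

**Lemma 5.** *Let u > 0 be continuous and f be C¹ on an open subset of $\mathbb R^n$. Put $u_\delta=u*\chi_\delta$. Then $f_\delta=((uf)*\chi_\delta)/u_\delta$ converges to f in C¹ on compact subsets.*

*Proof.* The value $f_\delta(x)$ is a weighted average of f over the δ-ball about x. So $|f(y)-f_\delta(x)|\le C\delta$ on that ball, and in particular $f_\delta\to f$ uniformly. The quotient rule gives
$$\partial_if_\delta(x)=\int\partial_i\chi_\delta(x-y)\,\frac{u(y)}{u_\delta(x)}\,\big(f(y)-f_\delta(x)\big)\,dy.$$
We have $\|\partial_i\chi_\delta\|_{L^1}\le C/\delta$, and $u(y)/u_\delta(x)\to1$ uniformly for $|x-y|\le\delta$. Replacing this ratio by 1 therefore changes the integral by o(1). The resulting integral is $(\partial_if*\chi_\delta)(x)$, which converges uniformly to $\partial_if$. ∎

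**Proposition 6.** *The manifold X of Section 3 has a smooth structure carrying a Lyapunov triple.*

*Proof.* By Whitney's theorems, we may identify X, by a C¹ diffeomorphism, with a smooth submanifold of some $\mathbb R^n$. Let r be the smooth retraction of a tubular neighbourhood onto X.

**Step 1: making the generator C¹.** We use Hart's averaging argument [H]. Put
$$a_T(x)=\frac1T\int_0^T\phi_\tau(x)\,d\tau\in\mathbb R^n.$$
As T → 0, the map $a_T$ tends to the inclusion in C¹. So $H=r\circ a_T$ is a C¹ diffeomorphism of X for small T > 0. Moreover
$$dH_x(R)=dr_{a_T(x)}\Big(\frac{\phi_T(x)-x}{T}\Big)$$
is a C¹ function of x. Hence $H_*R$ is a C¹ vector field.

Transport the flow and the tensors h, θ, μ by H, keeping the same names. Now R is C¹, the three tensors are still continuous, and (6) and Lemma 4 still hold.

**Step 2: smoothing the flux.** Let $\nu=\iota_R\mu$. Every smooth closed 1-form κ is a real linear combination of forms df with $f:X\to\mathbb R/\mathbb Z$ smooth. Since $\kappa\wedge\nu=\kappa(R)\mu$, Lemma 4 gives
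$$\int_X\kappa\wedge\nu=0\quad\text{for every smooth closed 1-form }\kappa.\tag{7}$$

Let $\nu_\delta$ be the pullback to X of the smooth form $(r^*\nu)*\chi_\delta$. Equivalently,
$$\nu_\delta=\int\chi_\delta(a)\,\Psi_a^*\nu\,da,\qquad\text{where }\Psi_a(x)=r(x-a).$$
For small a, the map $\Psi_a$ is a smooth diffeomorphism of X. So each $\Psi_a^*\nu$ satisfies (7), and hence so does $\nu_\delta$. Taking κ exact shows that $\nu_\delta$ is closed. Poincaré duality then shows that $\nu_\delta$ is exact.

Write $\mu=u\mu_0$, with $\mu_0$ a smooth volume form and u > 0 continuous. Then
$$r^*\nu=(u\circ r)\;r^*(\iota_R\mu_0),$$
and the second factor is C¹. Let $u_\delta$ be the restriction to X of $(u\circ r)*\chi_\delta$. Lemma 5, applied to each coefficient, gives $\nu_\delta/u_\delta\to\iota_R\mu_0$ in C¹.

Define a smooth vector field $R_\delta$ by
$$\iota_{R_\delta}\mu_0=\nu_\delta/u_\delta.$$
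Then $R_\delta\to R$ in C¹ and $\iota_{R_\delta}\nu_\delta=0$. For small δ, neither $R_\delta$ nor $\nu_\delta$ has a zero.

**Step 3: the Lyapunov form.** Let $q=h-\theta^2$. By (6),
$$\phi_1^*q-q=(e^2-1)h+(1-e^{-4})\theta^2,\qquad \int_0^1\phi_\tau^*q\,d\tau=c_1h-c_2\theta^2,\tag{8}$$
with constants $c_1,c_2>0$. The first form is positive definite on N. The second has signature (2,1). It is time-orientable, because the line field ker h is timelike and is oriented by θ.

Fix a smooth hyperplane field D transverse to R. For small δ, identify both N and $TX/\mathbb RR_\delta$ with D. Let $\Phi^\delta_\tau$ be the action on D induced by the flow of $R_\delta$. Since $R_\delta\to R$ in C¹, it converges to the action induced by $\phi_\tau$, uniformly for 0 ≤ τ ≤ 1.

Take a smooth quadratic form q′ on D that is uniformly close to q, and set
$$q_\delta=\int_0^1(\Phi_\tau^\delta)^*q'\,d\tau.$$
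This form is smooth, and
$$\mathcal L_{R_\delta}q_\delta=(\Phi_1^\delta)^*q'-q'.$$
If q′ is close enough to q and δ is small enough, then $\mathcal L_{R_\delta}q_\delta$ and $q_\delta$ are uniformly as close as we like to the two forms in (8). So $\mathcal L_{R_\delta}q_\delta$ is positive definite, and $q_\delta$ is time-orientable of signature (2,1). Thus $(R_\delta,\nu_\delta,q_\delta)$ is a Lyapunov triple. ∎

*Proof of Theorem A.* Propositions 6 and 1 give P and the form (3). A cocompact lattice Λ acts freely and properly discontinuously on P. The quotient M is a bundle over X with compact fibre G/Λ, so it is a closed 7-manifold. The primitive in (3) is G-invariant, so it descends to M. ∎

## 5. Proof of Theorem B

### Part 1

**Vector fields.** Lifting Y to the universal cover $\tilde M$ does not change $\sup_{B_r}|Y|$, so we work on $\tilde M$. Let Π be the deck group and o the base point.

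Let V be the space of infinitesimal automorphisms Y of $\tilde M$ such that $\sup_{B_r}|Y|=O(e^{\epsilon r})$ for every ϵ > 0. We must show that V = 0. The elements of V are Killing fields. So V is finite-dimensional, and $\|Y\|=\sup_{B_1}|Y|$ is a norm on it. The group Π preserves V.

Suppose V ≠ 0, and choose a non-zero irreducible Π-submodule W. For g ∈ Π we have $d(o,g^no)\le|n|\,d(o,go)$. So $\|g^n_*Y\|$ grows subexponentially in |n| for every Y ∈ W. All complex eigenvalues of g on W therefore have modulus one, and
$$|\operatorname{tr}_Wg|\le\dim W\qquad\text{for all }g\in\Pi.$$

We now apply Burnside's classical trace argument. Let $\mathcal A\subset\operatorname{End}W$ be the real algebra spanned by Π. It is finite-dimensional and has a faithful simple module, so it is simple. The radical of the form $\operatorname{tr}_W(ab)$ is a two-sided ideal not containing 1, so it is zero.

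Choose a basis $g_1,\dots,g_k$ of $\mathcal A$ from the image of Π. The linear map $a\mapsto(\operatorname{tr}_W(ag_i))_i$ is injective on $\mathcal A$ and bounded on Π. So the image of Π in GL(W) is a bounded group, and it preserves an inner product.

Let $Y_1,\dots,Y_m$ be an orthonormal basis of W. Each $\iota_{Y_i}\varphi$ is closed. The 4-form
$$\Xi=\sum_i\iota_{Y_i}\varphi\wedge\iota_{Y_i}\varphi$$
is therefore closed. It is also Π-invariant, so it descends to M. Since φ is exact, Stokes' theorem and (1) give
$$0=\int_M\Xi\wedge\varphi=6\int_M\sum_i|Y_i|^2\,\mathrm{vol}>0.$$
This contradiction shows that V = 0.

**Two-forms.** This part is a standard cut-off argument. Write φ = dψ on M, so that the lift of ψ to $\hat M$ is bounded. If ω has pure type, then $\omega\wedge\omega\wedge\varphi$ equals $2|\omega|^2\mathrm{vol}$ or $-|\omega|^2\mathrm{vol}$, according to the type.

Put $I(r)=\int_{B_r}|\omega|^2$. Let χ ≥ 0 be a 1-Lipschitz function equal to 1 on $B_r$ and to 0 outside $B_{r+1}$. If ω is closed, then
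$$I(r)\le\Big|\int\chi\,\omega\wedge\omega\wedge d\psi\Big|=\Big|\int d\chi\wedge\omega\wedge\omega\wedge\psi\Big|\le C\big(I(r+1)-I(r)\big).$$
Thus $I(r+1)\ge(1+C^{-1})I(r)$, which proves the claim. ∎

### Part 2

In Theorem A, the map P → M is a covering, and G acts freely on P preserving φ. The metric on P is complete and has bounded curvature, because it is lifted from M.

For a Killing field Y we have $|\nabla^2Y|\le C|\mathrm{Rm}|\,|Y|$. Grönwall's inequality for (Y,∇Y) along geodesics then shows that Y grows at most exponentially. ∎

### Part 3

The automorphism group of a closed exact G₂-manifold is a closed subgroup of the compact isometry group. Its Lie algebra is zero by part 1, so it is finite.

Conversely, let F be a finite group. A surface group of genus g surjects onto the free group of rank g. So we can choose a torsion-free cocompact lattice Λ with a surjection onto F. Let Λ′ be the kernel. Then
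$$\varpi:M'=P/\Lambda'\to M=P/\Lambda$$
is a connected regular covering with deck group F. We perturb φ on M so that its lift has no other automorphisms. Below, distances and exponential maps refer to the unperturbed metric.

**The perturbation.** Choose $p_0\in M$ and a basis $v_1,\dots,v_7$ of $T_{p_0}M$ whose vectors are shorter than the injectivity radius of M. Put $p_j=\exp_{p_0}v_j$. Choose exponents $1>a_0>a_1>\dots>a_7>0$.

Near each $p_j$, take coordinates x centred at $p_j$ in which $\varphi(p_j)=\varphi_0$. Let χ be a smooth compactly supported function on $\mathbb R^7$ that equals 1 near 0. Define
$$\varphi_\varepsilon=\varphi+\sum_{j=0}^7\varepsilon^{-a_j}\,d\Big(\tfrac12\chi(x/\varepsilon)\,x_1^2\,dx_{23}\Big),$$
where the j-th term is written in the j-th chart.

The j-th term is supported within distance O(ε) of $p_j$. It has size $O(\varepsilon^{1-a_j})$, and its first derivatives have size $O(\varepsilon^{-a_j})$. So $\varphi_\varepsilon\to\varphi$ uniformly, and $\varphi_\varepsilon$ is an exact G₂-structure for small ε.

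Let $t_\varepsilon=|d{*\varphi_\varepsilon}|$, with the star and the norm taken with respect to $\varphi_\varepsilon$. This function is $O(\varepsilon^{-a_j})$ on the j-th support, and is bounded outside the supports. We claim that there is a constant $c_0>0$ such that, for small ε,
$$t_\varepsilon(p_j)\ge c_0\,\varepsilon^{-a_j}.\tag{9}$$

Near $p_j$ the perturbation is $\varepsilon^{-a_j}x_1dx_{123}$. Once the value of a G₂-structure at a point is fixed, the differential of its dual 4-form at that point is linear in its first derivatives. The dual 4-form of $\varphi_0+x_1dx_{123}$ is
$$(1+x_1)^{-2/3}dx_{4567}+(1+x_1)^{1/3}({*\varphi_0}-dx_{4567}).$$
Its differential at 0 is non-zero. This proves (9).

**Automorphisms are close to deck transformations.** Let $\varepsilon_n\to0$, and let $f_n$ be an automorphism of $(M',\varpi^*\varphi_{\varepsilon_n})$. The metrics converge uniformly. By Arzelà–Ascoli, a subsequence of the $f_n$ converges uniformly to a distance-preserving map f of M′. By compactness and the Myers–Steenrod theorem, f is a smooth isometry.

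Each $f_n$ preserves $t_{\varepsilon_n}\circ\varpi$. By (9) and the upper bounds, f maps the finite set $\varpi^{-1}\{p_0,\dots,p_j\}$ into itself for every j. Since f is injective, it preserves each fibre $\varpi^{-1}(p_j)$.

After composing with a deck transformation, we may assume that f fixes a lift $\tilde p_0$ of $p_0$. Only one lift of $p_j$ lies at distance $|v_j|$ from $\tilde p_0$, so f fixes that lift too. Hence $df_{\tilde p_0}$ fixes the lifts of $v_1,\dots,v_7$, and f is the identity.

It follows that, for each δ > 0 and all sufficiently small ε, every automorphism of $\varpi^*\varphi_\varepsilon$ is uniformly within δ of an element of F.

**Conclusion.** We use Newman's theorem (see [Dr]): on a closed connected Riemannian manifold there is $\delta_0>0$ such that no non-trivial finite group acts effectively by homeomorphisms with all orbits of diameter less than $\delta_0$.

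Choose $\delta<\delta_0/2$ so that each non-trivial element of F has uniform distance more than 3δ from the identity. Fix a correspondingly small ε. Let K be the set of automorphisms of $\varpi^*\varphi_\varepsilon$ within δ of the identity.

A product of two elements of K is within 2δ of the identity. It is also within δ of some element of F, and that element must therefore be the identity. So K is closed under products, and it is a subgroup of the finite automorphism group. Its orbits have diameter at most 2δ, so K is trivial by Newman's theorem.

Every automorphism lies in F·K. Hence $\operatorname{Aut}(M',\varpi^*\varphi_\varepsilon)=F$. ∎

## 6. A consequence for the Laplacian flow

Fowdar observes that his theorem prevents the use of continuous symmetry in the search for compact expanders. On our examples, the symmetry of the covering space can still be used.

**Corollary 7.** *Let φ be a G-invariant closed G₂-structure on P. For every cocompact lattice Λ, the Laplacian flow on P/Λ starting at φ lifts to a G-invariant flow on P for as long as it exists.*

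*Proof.* On closed manifolds the flow exists for a short time and is unique [BX]. Fix a cocompact arithmetic lattice $\Lambda_0$. Its commensurator is dense in G. Let φ(t) be the lift to P of the flow on $P/\Lambda_0$.

If g lies in the commensurator, then φ(t) and $g^*\varphi(t)$ descend to a common closed quotient of P and have the same initial value. So they agree. By density, φ(t) is G-invariant. It therefore descends to P/Λ, where it is the Laplacian flow by uniqueness.

This proves invariance for a short time. Invariance is a closed condition in t, and the argument can be restarted at any time at which it holds. So it holds on the whole interval of existence. ∎

Thus the Laplacian flow on the closed exact manifolds of Theorem A reduces to a system on the 4-manifold X. Taking $SO(2)\subset G$, its lift to P is a complete solution with a free circle symmetry, governed by the S¹-invariant equations of [Fo].
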